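\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\lc}{\log\tfrac1c}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ee}{\mathbf e}

\begin{document}

\title[Slow traveling waves without symmetry]{Uniqueness and stability of slow traveling waves for the 2D Gross--Pitaevskii equation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite energy traveling waves of small speed $c$ for the planar Gross--Pitaevskii equation, assuming neither symmetry nor a variational characterization. We first show that a wave with energy $O(\log\frac1c)$ has energy $2\pi m\log\frac1c+O(1)$ for a positive integer $m$, and that $m=2$ never occurs. We then prove uniqueness for $m=1$. Hence, up to translation and phase, the vortex pair is the only nonconstant wave with energy below $6\pi\log\frac1c-C_0$. This threshold is optimal up to the constant $C_0$. The previous result, due to Chiron and Pacherie, required a reflection symmetry and energy at most $2\pi\log\frac1c+O(1)$. As a consequence, the mountain pass waves of B\'ethuel and Saut are energy minimizers at fixed momentum, and so are orbitally stable. The proof combines blow-up analysis, the nondegeneracy of the vortex and Pohozaev identities.
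\end{abstract}

\maketitle
{\small\noindent{\bf Keywords:} Gross--Pitaevskii equation; Traveling waves; Uniqueness; Energy gap; Orbital stability; Pohozaev identity.}

\section{Introduction and main results}

A planar superfluid at rest at infinity is modeled by the Gross--Pitaevskii equation
\begin{equation}\label{GP}
i\partial_t\Psi+\Delta\Psi+(1-|\Psi|^2)\Psi=0\quad\text{in }\R\times\R^2 .
\end{equation}
With $\langle z,w\rangle=\operatorname{Re}(z\bar w)$, its energy and vertical momentum are
\[
E(u)=\int_{\R^2}e,\quad e=\frac12|\nabla u|^2+\frac14(1-|u|^2)^2,\qquad P(u)=\frac12\int_{\R^2}\langle i\partial_2u,u-1\rangle ,
\]
where $u$ is normalized to tend to $1$ at infinity. A solution of the form $\Psi=u(x_1,x_2+ct)$ has a profile satisfying
\begin{equation}\label{TW}
ic\,\partial_2u+\Delta u+(1-|u|^2)u=0\quad\text{in }\R^2 .
\end{equation}
By a \emph{wave} we mean a nonconstant finite energy solution of \eqref{TW} with $c>0$. Every wave has $c<\sqrt2$ \cite{G1,G3}. Two waves are \emph{equivalent} if they differ by a translation and a constant phase factor.

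\subsection{Traveling waves for the 2D Gross--Pitaevskii equation}
Jones and Roberts \cite{JR} computed a branch of waves which, for small $c$, consist of a vortex and an antivortex at distance about $2/c$. The first existence proof is due to B\'ethuel and Saut \cite{BS}. By a mountain pass argument they obtained, for every small $c$, a wave with
\begin{equation}\label{BSenergy}
E(u)=2\pi\lc+O(1).
\end{equation}
B\'ethuel, Gravejat and Saut \cite{BGS} later found waves as solutions of
\[
E_{\min}(p)=\inf\{E(u)\mid P(u)=p\},
\]
and Chiron and Pacherie \cite{CP1} built a smooth branch $Q_c$ of vortex pairs by gluing. For existence in the whole subsonic range we refer to \cite{BR,GLQW}.

The vortex pair is not the only slow wave. Liu and Wei \cite{LW} constructed waves whose vortices lie near the rescaled roots of Adler--Moser polynomials. The simplest one after the pair has three vortices and three antivortices.

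\subsection{Uniqueness and stability of traveling waves}
The following facts about minimizers are known. Stability refers to the semi-distance $D_0(u,w)=\|\nabla u-\nabla w\|_{L^2}+\||u|-|w|\|_{L^2}$.

\begin{proposition}[\cite{BGS,CM,CP3}]\label{known}
For each $p>0$ the infimum $E_{\min}(p)$ is attained by a wave, and the set of minimizers is orbitally stable under the flow of \eqref{GP}. For large $p$, every minimizer is equivalent to the member of the branch $Q_c$ that has momentum $p$.
\end{proposition}

Much less is known about waves that are not minimizers. It has been conjectured that the different constructions of the pair give the same branch, see \cite[Section 1.2]{CP3}. For the solutions of \cite{BS}, the question was raised in the introduction of \cite{BGS}. To our knowledge the strongest result so far is \cite[Theorem 1.11]{CP3}: for each $\Lambda$, a wave of sufficiently large momentum is equivalent to $Q_c$ provided that
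\[
u(-x_1,x_2)=u(x_1,x_2)\qquad\text{and}\qquad E(u)\le 2\pi\log P(u)+\Lambda .
\]
The symmetry is essential to that proof. As explained in \cite{CP3}, without it the coercivity constant of the linearized operator studied in \cite{CP2} tends to zero with $c$.

\emph{We remove the symmetry assumption, and we raise the energy threshold from $2\pi\log P$ to its optimal value $6\pi\log P$.}

\subsection{Main results and ideas of proof}
There are three results: a quantization theorem for slow waves, a uniqueness theorem, and its consequences for stability.

\subsubsection{A general quantization theorem}
We consider waves such that, for a fixed $K$,
\begin{equation}\label{H}
E(u)\le K\lc\qquad\text{or}\qquad cP(u)\le K .
\end{equation}

\begin{theorem}\label{thmQ}
For all $K,\epsilon>0$ there are $c_1,C_1>0$ with the following property. For each wave with $c<c_1$ that satisfies \eqref{H}, there is an integer $m\ge1$, $m\ne2$, such that
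\[
\big|E(u)-2\pi m\lc\big|\le C_1,\qquad |cP(u)-2\pi m|\le\epsilon .
\]
\end{theorem}

We call $m$ the \emph{level} of the wave. The proof applies local Pohozaev identities at every scale between the core size and $1/c$. For the stationary Ginzburg--Landau equation this way of balancing vortices goes back to \cite{BBH,CoM}, see also \cite{SS,Se}. To rule out $m=2$ we must also exclude two pairs at an arbitrarily large distance from each other. This requires a far-field estimate that is uniform in that distance.

\subsubsection{Uniqueness below the third level}

\begin{theorem}\label{thmU}
There are $c_0,C_0>0$ such that every wave with $c<c_0$ and
\[
E(u)\le 6\pi\lc-C_0
\]
is equivalent to $Q_c$. Moreover, for each $\delta>0$ there is $c_\delta>0$ such that every wave with $c<c_\delta$ and $cP(u)\le6\pi-\delta$ is equivalent to $Q_c$.
\end{theorem}

\begin{remark}
Neither constant $6\pi$ can be increased, because the six-vortex waves of \cite{LW} have level three (Proposition \ref{sharp}).
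\end{remark}

We follow the scheme that Cao, Lai, Qin, Zhan and Zou \cite{CLQZZ} used for thin vortex rings of the Euler equation, see also \cite{CGPY}. One describes all concentrated solutions by blowing up, and normalizes the difference of two of them. Nondegeneracy shows that the limit of this difference is generated by symmetries, and Pohozaev identities remove the remaining translation. Uniqueness then identifies the given solution with a variational one, which is stable. For Ginzburg--Landau vortices in bounded domains, a related uniqueness theory was developed in \cite{PR}.

Two changes adapt the scheme to \eqref{TW}. First, we compare waves of equal \emph{momentum} rather than equal speed. The Pohozaev identities for dilations and rotations then control the difference of the speeds and both components of the relative translation of the vortices, and no refined approximate solution is needed. Second, we normalize the phase separately at each vortex. Conservation of mass allows this, and it removes the weakly coercive relative phase that the symmetry excludes in \cite{CP3}.

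\subsubsection{Stability of slow waves}

\begin{corollary}\label{corS}
\begin{itemize}
\item[(i)] After decreasing $c_0$ if necessary, each wave $u$ with $c<c_0$ and $E(u)\le6\pi\lc-C_0$ minimizes the energy at its own momentum. It is orbitally stable: for every $\epsilon>0$ there is $\delta>0$ such that finite energy solutions of \eqref{GP} with $D_0(\Psi(0),u)<\delta$ satisfy
\[
\sup_t\ \inf_{y\in\R^2,\,\alpha\in\R}D_0\big(\Psi(t),e^{i\alpha}u(\cdot-y)\big)\le\epsilon .
\]
This applies to the waves of B\'ethuel and Saut, which are therefore equivalent to $Q_c$ for small $c$.
\item[(ii)] There are $p_0,C_2>0$ such that every wave with $P(u)\ge p_0$ satisfies either $E(u)=E_{\min}(P(u))$ or $E(u)>6\pi\log P(u)-C_2$.
\end{itemize}
\end{corollary}

\begin{remark}
The stability of $Q_c$ itself is due to \cite{CM,CP3}. What is new is that no other wave lies below the threshold. Our results do not cover waves for which only the action $E-cP$ is known to be small.
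\end{remark}

Section \ref{secQ} proves Theorem \ref{thmQ}, and Section \ref{secU} proves Theorem \ref{thmU}. Stability and optimality are treated in Section \ref{secS}. Two technical lemmas are proved in the appendices.

We work with sequences of waves with $c=c_n\to0$, usually omit the index $n$, and take $n$ large. Constants $C$ do not depend on $n$. The symbol $\omega(\ell)$ denotes any quantity with $\lim_{\ell\to\infty}\limsup_{n\to\infty}|\omega(\ell)|=0$. We write $\|\cdot\|_q$ for the norm of $L^q(\R^2)$, $x^\perp=(-x_2,x_1)$ and $x\wedge y=x_1y_2-x_2y_1$, and we identify $\R^2$ with $\mathbb C$ when convenient.

\section{A general quantization theorem}\label{secQ}

\subsection{Known results and basic identities}
Let $V_\pm=\varrho(|x|)e^{\pm i\vartheta}$ be the radial vortices of degree $\pm1$ for
\begin{equation}\label{GL}
\Delta U+(1-|U|^2)U=0\quad\text{in }\R^2 .
\end{equation}
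Here $\varrho(0)=0$, $\varrho'(0)>0$, $\varrho>0$ on $(0,\infty)$, $1-\varrho^2=O(r^{-2})$ and $\varrho'=O(r^{-3})$. We use the following published results.

\begin{proposition}\label{facts}
\begin{itemize}
\item[(a)] \cite{Fa,G2,BGS} Waves are smooth, and $\|\nabla^ku\|_\infty\le C_k$ for all $k\ge0$, with absolute constants $C_k$. After multiplication by a constant phase, each wave satisfies $u-1=O(|x|^{-1})$ and $|\nabla u|+|1-|u|^2|=O(|x|^{-2})$, with constants depending on $u$.
\item[(b)] \cite{BMR,Mi} If $U$ solves \eqref{GL} and $\int(1-|U|^2)^2<\infty$, then $|U|\to1$ at infinity and $\int(1-|U|^2)^2=2\pi d^2$, where $d$ is the degree at infinity. If $d=0$, then $U$ is constant. If $d=\pm1$, then $U$ is a translate of $e^{i\beta}V_\pm$ for some $\beta\in\R$.
\item[(c)] \cite[Theorem 3.2]{PR} For $V=V_\pm$, every bounded solution of
\begin{equation}\label{lin}
\Delta w+(1-|V|^2)w-2\langle V,w\rangle V=0\quad\text{in }\R^2
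\end{equation}
is a real linear combination of $\partial_1V$, $\partial_2V$ and $iV$.
\end{itemize}
\end{proposition}

For a wave $u$ put
\begin{gather*}
\rho=|u|,\qquad \eta=1-\rho^2,\qquad\sigma=1-\rho,\qquad j=\langle iu,\nabla u\rangle,\\
J=\langle i\partial_1u,\partial_2u\rangle=\tfrac12\curl j,\qquad T_{kl}=e\,\delta_{kl}-\langle\partial_ku,\partial_lu\rangle .
\end{gather*}
Where $u\neq0$ we write $\nabla\theta=j/\rho^2$. Scalar products of \eqref{TW} with $iu$, $\partial_ku$ and $u/\rho$ give
\begin{gather}
\dv\big(j-\tfrac c2\eta\,\ee_2\big)=0,\qquad \dv T=-cJ\,\ee_1,\label{cons}\\
-\Delta\sigma+\rho(1+\rho)\sigma=\rho\big(|\nabla\theta|^2+c\,\partial_2\theta\big)\quad\text{where }u\ne0.\label{amp}
\end{gather}

\begin{lemma}[Pohozaev identities]
For $\chi\in C_c^\infty(\R^2)$, $a\in\R^2$ and $r>0$,
\begin{gather}
\int T\nabla\chi=c\Big(\int\chi J\Big)\ee_1,\label{force}\\
\frac12\int_{B_r(a)}\eta^2\le r\int_{\partial B_r(a)}e+cr\int_{B_r(a)}e,\label{locP}\\
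cP=\frac12\int\eta^2,\qquad \int xJ\,dx=P\,\ee_1.\label{globP}
\end{gather}
\end{lemma}

\begin{proof}
Testing the second equation in \eqref{cons} with $\chi$ gives \eqref{force}. Test it with $x-a$ on $B_r(a)$, and use $\operatorname{tr}T=\eta^2/2$, $T\nu\cdot\nu\le e$ and $|J|\le e$, to get \eqref{locP}. Testing with $x$ and $x^\perp$ on $\R^2$ gives $c\int x_1J=\frac12\int\eta^2$ and $\int x_2J=0$. Finally $2J=\curl\langle i(u-1),\nabla u\rangle$, so $\int x_1J=P$. The terms at infinity vanish by Proposition \ref{facts}(a).
\end{proof}

Locally, a curl-free and divergence-free field $w=w_1+iw_2$ has $\bar w$ holomorphic. For such a field the tensor $T_w=\frac12|w|^2I-w\otimes w$ is divergence free, and $T_w\nu=-\frac12w^2\bar\nu$. Suppose $p$ is an isolated singularity of $w$, the function $\chi$ equals $1$ near $p$, and $\operatorname{supp}\chi$ contains no other singularity. Then we have Blasius' formula
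\begin{equation}\label{blas}
\overline{\int T_w\nabla\chi}=-\frac i2\oint\bar w^2\,dz=\pi\operatorname{Res}_p\bar w^2 .
\end{equation}

\subsection{Rough estimates by blowing up}
For the rest of this section, $u=u_n$ is a sequence of waves with $c\to0$ that satisfies \eqref{H}. We pass to subsequences freely. In particular, the same alternative in \eqref{H} holds for all $n$.

\begin{lemma}\label{cores}
There are $N\ge0$ points $a_i=a_i^n$, with $|a_i-a_j|\to\infty$ for $i\neq j$, and solutions $U_i$ of \eqref{GL} of degrees $d_i\ne0$ with $\int(1-|U_i|^2)^2=2\pi d_i^2$, such that $u(a_i+\cdot)\to U_i$ in $C^k_{loc}$ for all $k$. Moreover, with $\Om_\ell=\R^2\setminus\bigcup_iB_\ell(a_i)$,
\begin{equation}\label{small}
\sup_{\Om_\ell}\big(|\eta|+|\nabla u|\big)=\omega(\ell).
\end{equation}
\end{lemma}

\begin{proof}
We first claim that, for any finitely many sequences of points $x_1,\dots,x_k$ and any fixed $\ell$,
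\begin{equation}\label{count}
\limsup_{n\to\infty}\int_{\bigcup_iB_\ell(x_i)}\eta^2\le4K .
\end{equation}
If $cP\le K$, this follows from \eqref{globP}. Suppose that $E\le K\lc$. Call $r\in[2\ell,c^{-1/2}]$ admissible if no distance $|x_i-x_j|$ lies in $[r/4,4r]$. The admissible radii have measure at least $\frac12\lc-C$ with respect to $dr/r$. For admissible $r$, the relation $|x_i-x_j|<r/4$ is an equivalence. Let $I_r$ consist of the least index of each class. The discs $B_r(x_i)$, $i\in I_r$, are disjoint and cover $\bigcup_iB_\ell(x_i)$. Thus \eqref{locP} gives
\[
\frac12\int_{\bigcup_iB_\ell(x_i)}\eta^2\le r\sum_{i\in I_r}\int_{\partial B_r(x_i)}e+c^{1/2}E .
\]
The circles that occur here for the various admissible $r$ are pairwise disjoint. Indeed, let $r\le r'$, $i\in I_r$, $i'\in I_{r'}\subset I_r$ and $i\neq i'$. Then $|x_i-x_{i'}|>4r$, and this distance is either larger than $4r'$ or smaller than $r'/4$. In both cases the two circles do not meet. Dividing by $r$ and integrating over the admissible radii proves \eqref{count}.

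For any sequence of points $x^n$, a subsequence of $u(x^n+\cdot)$ converges in $C^k_{loc}$ to a solution $U$ of \eqref{GL}. By \eqref{count} and Proposition \ref{facts}(b), either $U$ is a constant of modulus one, or it has nonzero degree and $\int(1-|U|^2)^2\ge2\pi$. By \eqref{count} again, at most $2K/\pi$ mutually diverging sequences can have nonconstant limits. Choose a subsequence and such a family with $N$ maximal. Then all limits along points that diverge from the $a_i$ are constants of modulus one, which is \eqref{small}.
\end{proof}

\subsection{Refined estimates away from the cores}
We call the $a_i$ the \emph{cores}. Let $\delta_0$ be a small absolute constant. Fix $L$ so large that $|\eta|+|\nabla\theta|\le\delta_0$ on $\Om_L$, and that $u$ has degree $d_i$ on $\partial B_L(a_i)$. Since $u$ has a limit at infinity, $\sum d_i=0$. Let $\zeta$ be a cutoff, with derivatives bounded uniformly in $n$, equal to $0$ outside $\Om_L$ and to $1$ on $\Om_{L+1}$. Put $\mathcal C=\R^2\setminus\Om_{L+1}$ and
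\[
v=\zeta\nabla\theta,\qquad \mu=\curl v,\qquad b=\frac{x^\perp}{2\pi|x|^2}*\mu .
\]
The function $\mu$ is bounded, is supported in $\overline{\mathcal C}$, and has integral $2\pi d_i$ near $a_i$. By \eqref{cons},
\begin{equation}\label{F}
\dv v=\dv F,\qquad F=\eta v-(1-\zeta)j+\tfrac c2\eta\,\ee_2 .
\end{equation}
The fields $v$, $b$ and $F$ lie in $L^2$. Hence
\begin{equation}\label{hodge}
v=b+\mathcal RF,\qquad \mathcal R=\nabla\Delta^{-1}\dv ,
\end{equation}
and the two terms are orthogonal in $L^2$.

Let $Y\ge0$ be the kernel of $(1-\Delta)^{-1}$, so that $\|Y\|_1=1$. Suppose that $-\Delta s+Ws=f$ on $\Om_L$, where $W\ge1$ and $s\to0$ at infinity. Kato's inequality and the maximum principle, applied to $\zeta s$, give
\begin{equation}\label{kato}
|\zeta s|\le Y*\big(\zeta|f|+C\,\mathbf 1_{\mathcal C\cap\Om_L}(|s|+|\nabla s|)\big).
\end{equation}
Also, testing \eqref{amp} with $\chi^2\sigma$, for a cutoff $\chi$ supported in $\Om_{L+1}$, gives
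\begin{equation}\label{cacc}
\int\chi^2(|\nabla\sigma|^2+\sigma^2)\le C\int\chi^2(|v|^4+c^2|v|^2)+C\int|\nabla\chi|^2\sigma^2 .
\end{equation}

\begin{lemma}\label{ext}
We have $N\ge1$, and the following estimates hold.
\begin{itemize}
\item[(i)] $\|v\|_q\le C$ for $\frac52\le q\le\infty$, and $\|v\|_{L^q(\Om_\ell)}=\omega(\ell)$ for $3\le q\le\infty$.
\item[(ii)] $|\eta|\le g_1+g_2$, where $\|g_1\|_{3/2}+\|g_1\|_2\le C$ and $\|g_2\|_2\le Cc\|v\|_2$.
\item[(iii)] $\|\eta\|_2+\|v-b\|_2\le C$ and $\|v-b\|_{L^2(\Om_\ell)}=\omega(\ell)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{amp} and \eqref{kato},
\begin{equation}\label{g12}
|\eta|\le g_1+g_2,\qquad g_1=C\big(\mathbf 1_{\mathcal C}+Y*(\mathbf 1_{\mathcal C}+|v|^2)\big),\qquad g_2=Cc\,Y*|v| .
\end{equation}
If $N=0$, then $b=0$, $\mathcal C=\emptyset$ and $\|\eta\|_\infty+\|v\|_\infty\to0$. In that case \eqref{g12} gives $\|\eta\|_2=o(1)\|v\|_2$, and \eqref{hodge} gives $\|v\|_2\le\|F\|_2=o(1)\|v\|_2$. So $u$ is constant, which is excluded.

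Take $q=5/2$. Since $|b|\le C\sum_i(1+|x-a_i|)^{-1}$, we have $\|b\|_q\le C$. As $v$ is bounded, \eqref{g12} gives $\|\eta\|_q\le C(1+\|v\|_q)$. The operator $\mathcal R$ is bounded on $L^q$, with a norm $C_*$ that is an absolute constant. Therefore
\[
\|v\|_q\le C+C_*\delta_0\|v\|_q+Cc(1+\|v\|_q).
\]
We require $C_*\delta_0\le1/2$, and obtain $\|v\|_{5/2}\le C$. Interpolation with \eqref{small} proves (i), and then (ii) follows from \eqref{g12}.

If $cP\le K$, then $\|\eta\|_2\le C$ by \eqref{globP}. If $E\le K\lc$, then $c\|v\|_2\to0$, and the same bound follows from (ii). Consequently $\|F\|_2\le C$, and $\|F\|_{L^2(\Om_\ell)}=\omega(\ell)$ by \eqref{small}. The first bound gives $\|v-b\|_2\le C$. For the tail, split $F=F\mathbf 1_{\Om_\ell}+F\mathbf 1_{\R^2\setminus\Om_\ell}$. The kernel of $\mathcal R$ is $O(|x|^{-2})$, so for $\ell'\ge2\ell$,
\[
\|\mathcal RF\|_{L^2(\Om_{\ell'})}\le\omega(\ell)+C_\ell/\ell' .
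\]
Letting $\ell'\to\infty$ and then $\ell\to\infty$ completes the proof.
\end{proof}

\subsection{The balance of the cores}

\begin{lemma}\label{balance}
Let $a$ be a core, and let $\ell=\ell_n\to\infty$ with $c\ell\to\lambda\in[0,\infty)$. Suppose that each $(a_i-a)/\ell$ converges in $\mathbb C\cup\{\infty\}$. Let $p_\alpha$ be the distinct finite limits, and let $D_\alpha$ be the sum of the degrees of the cores with limit $p_\alpha$. Then
\begin{equation}\label{bal}
D_\alpha\Big(\lambda+2\sum_{\beta\ne\alpha}\frac{D_\beta}{p_\alpha-p_\beta}\Big)=0\qquad\text{for every }\alpha .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal K$ be a compact set containing no $p_\alpha$. By Lemma \ref{ext}(iii) and the definition of $b$,
\[
\ell\,v(a+\ell\,\cdot)\to w\quad\text{in }L^2(\mathcal K),\qquad \bar w(z)=-i\sum_\alpha\frac{D_\alpha}{z-p_\alpha}.
\]
In particular $v$ is bounded in $L^2(a+\ell\mathcal K)$, and it tends to zero uniformly there. Applying \eqref{cacc} on a slightly larger set, we get $\|\sigma\|_{H^1(a+\ell\mathcal K)}\to0$. On $\Om_{L+1}$ we have
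\begin{equation}\label{Tpolar}
T=\rho^2\big(\tfrac12|v|^2I-v\otimes v\big)+O(|\nabla\sigma|^2+\sigma^2).
\end{equation}
Let $\chi$ equal $1$ near $p_\alpha$, with support containing no other $p_\beta$, and put $\chi_\ell=\chi((\cdot-a)/\ell)$. Then $\ell\int T\nabla\chi_\ell\to\int T_w\nabla\chi$. Since $j=v-\eta v$ on $\Om_{L+1}$,
\begin{equation}\label{chiJ}
\int\chi_\ell J=-\frac12\int\nabla\chi_\ell\wedge j=\frac12\int\chi_\ell\,\mu+\frac12\int\eta\,\nabla\chi_\ell\wedge v ,
\end{equation}
and this tends to $\pi D_\alpha$. Thus \eqref{force} and \eqref{blas} give $\operatorname{Res}_{p_\alpha}\bar w^2=\lambda D_\alpha$, which is \eqref{bal}.
\end{proof}

Put $r_{ij}=|a_i-a_j|$. We may assume that $c(a_i-a_j)$ and $(a_i-a_j)/r_{kl}$, $k\ne l$, all converge in $\mathbb C\cup\{\infty\}$. A nonempty set $I$ of cores is a \emph{cluster} if its diameter is $o(1/c)$, and is also negligible compared with the distance from $I$ to the other cores. Single cores are clusters. A \emph{group} is an equivalence class for the relation $cr_{ij}=O(1)$.

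\begin{lemma}\label{cluster}
Every cluster $I$ satisfies $(\sum_{i\in I}d_i)^2=\sum_{i\in I}d_i^2$. Every group has total degree zero.
\end{lemma}

\begin{proof}
For the first claim we argue by induction on the size of $I$, the case of one core being trivial. Apply Lemma \ref{balance} with $a\in I$ and $\ell$ the diameter of $I$, so that $\lambda=0$. The points $p_\alpha$ split $I$ into smaller clusters. Multiplying \eqref{bal} by $p_\alpha$ and summing gives $\sum_{\alpha\ne\beta}D_\alpha D_\beta=0$, that is, $(\sum D_\alpha)^2=\sum D_\alpha^2$. The induction hypothesis gives the claim. For a group, take $\ell=1/c$ and sum \eqref{bal} over $\alpha$.
\end{proof}

Since $\sum d_i=0$, the number $\sum d_i^2$ is even. We define the level $m\ge1$ of the sequence by $2m=\sum d_i^2$.

\begin{proposition}\label{quant}
We have $E=2\pi m\lc+O(1)$ and $cP\to2\pi m$. Moreover,
\begin{equation}\label{tails}
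\|v\|_2^2\le C\lc,\qquad\|\sigma\|_{H^1(\Om_\ell)}=\omega(\ell),\qquad\int_{\Om_\ell}|\eta||v|=\omega(\ell).
\end{equation}
\end{proposition}

\begin{proof}
Put $S(r)=\sum_{r_{ij}<r}d_id_j$, where the sum includes $i=j$. Using $\sum d_i=0$, we find
\begin{equation}\label{benergy}
\frac12\|b\|_2^2=-\frac1{4\pi}\iint\log|x-y|\,\mu(x)\mu(y)=-\pi\sum_{i\ne j}d_id_j\log r_{ij}+O(1)=\pi\int_1^\infty S(r)\frac{dr}r+O(1).
\end{equation}
Suppose that $r=r_n\ge1$ is such that $cr$ and each ratio $r_{ij}/r$ tend to $0$ or $\infty$. Then $r_{ij}<r$ is an equivalence relation. Its classes are clusters if $cr\to0$, and are unions of groups if $cr\to\infty$. By Lemma \ref{cluster}, $S(r)=2m$ in the first case and $S(r)=0$ in the second. Arguing by contradiction, we obtain a constant $\Lambda$ such that, for large $n$, $S(r)=2m\mathbf 1_{\{r<1/c\}}$ unless $r$ is within a factor $\Lambda$ of $1/c$ or of some $r_{ij}$. The exceptional radii have bounded measure for $dr/r$, and $S$ is bounded. By \eqref{hodge} and Lemma \ref{ext}(iii), it follows that
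\[
\tfrac12\|v\|_2^2=\tfrac12\|b\|_2^2+O(1)=2\pi m\lc+O(1).
\]
Now use \eqref{cacc} with a cutoff that equals $1$ on $\Om_{2\ell}$ and vanishes outside $\Om_\ell$. This gives
\[
\|\sigma\|_{H^1(\Om_{2\ell})}^2\le C\|v\|_{L^4(\Om_\ell)}^4+Cc^2\lc+C\ell^{-2}=\omega(\ell).
\]
By Lemma \ref{ext}(i) and (ii),
\[
\int_{\Om_\ell}|\eta||v|\le\|g_1\|_{3/2}\|v\|_{L^3(\Om_\ell)}+Cc\|v\|_2^2=\omega(\ell).
\]
This proves \eqref{tails}. Since $\int|\eta||v|^2\le\|\eta\|_2\|v\|_4^2\le C$, we get $E=\frac12\|v\|_2^2+O(1)$. Finally, \eqref{globP}, \eqref{tails} and Lemma \ref{cores} give $cP\to\frac12\sum_i\int(1-|U_i|^2)^2=2\pi m$.
\end{proof}

\subsection{Exclusion of the second level}

\begin{proposition}\label{not2}
The level $m$ is different from $2$.
\end{proposition}

\begin{proof}
If $m=2$, there are two cores of degree $1$ and two of degree $-1$. By Lemma \ref{cluster}, a cluster of $k$ cores has a total degree $D$ with $D^2=k$. This is impossible for $k=2,3$, and also for $k=4$ because then $D=0$. Hence all $cr_{ij}$ stay away from zero. As groups have degree zero, there are two cases.

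\emph{Case 1: the four cores form one group.} Apply Lemma \ref{balance} with $\ell=1/c$. Let $f$ and $g$ be the monic quadratic polynomials whose roots are the limits of the positive and of the negative cores. The equations \eqref{bal} say that
\[
\Pi=f''g-2f'g'+fg''+f'g-fg'
\]
vanishes at these four distinct points. This is the classical polynomial form of the equilibrium condition, see \cite{BC,LW}. After a translation, $f=z^2+\alpha z+\beta$ and $g=z^2-\alpha z+\beta'$. Then
\[
\Pi=-2(2+\alpha)z^2+2(\beta'-\beta)z+(2+\alpha)(\beta+\beta')+2\alpha^2 .
\]
So $\Pi\equiv0$. The leading coefficient gives $\alpha=-2$, and then the constant term equals $8$. This is a contradiction.

\emph{Case 2: there are two groups, each a pair $a_+,a_-$ of opposite degrees.} By \eqref{bal}, each pair satisfies $c(a_+-a_-)\to2\ee_1$. Let $a$ and $a'$ be the two negative cores, and put $\ell=|a-a'|$, so that $c\ell\to\infty$. We may assume $(a'-a)/\ell\to p$, where $|p|=1$. Lemma \ref{far} in Appendix \ref{appA} shows that, for compact $\mathcal K\subset\mathbb C\setminus\{0,p\}$,
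\[
c\ell^2v(a+\ell\,\cdot)\to w\ \text{ in }L^2(\mathcal K),\qquad c\ell\,\|\sigma\|_{H^1(a+\ell\mathcal K)}\to0,\qquad\bar w=-2i\Big(\frac1{z^2}+\frac1{(z-p)^2}\Big).
\]
Take $\chi\in C_c^\infty(B_{1/2}(0))$ equal to $1$ near $0$, and put $\chi_\ell=\chi((\cdot-a)/\ell)$. By \eqref{Tpolar}, $c^2\ell^3\int T\nabla\chi_\ell\to\int T_w\nabla\chi$. In \eqref{chiJ} we now have $\int\chi_\ell\mu=0$, so $c^2\ell^3\int\chi_\ell J\to0$. Thus \eqref{force} and \eqref{blas} give $\operatorname{Res}_0\bar w^2=0$. However, $\operatorname{Res}_0\bar w^2=-16/p^3\ne0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thmQ}:}
If the theorem failed, there would be waves $u_n$ with $c_n<1/n$ that satisfy \eqref{H} and violate the conclusion with $C_1=n$. Propositions \ref{quant} and \ref{not2}, applied to a subsequence, contradict this. \qed

\section{Uniqueness of vortex pairs}\label{secU}

The main result of this section is the following.

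\begin{proposition}\label{uniq}
Let $u_n$ and $\tilde u_n$ be sequences of waves as in Section \ref{secQ}, both of level one, with $P(u_n)=P(\tilde u_n)$. Then $u_n$ and $\tilde u_n$ are equivalent along a subsequence.
\end{proposition}

Quantities attached to $\tilde u$ carry a tilde. Both $cP$ and $\tilde cP$ tend to $2\pi$, so $\tilde c/c\to1$. The proof has three steps.
\begin{itemize}
\item[Step 1.] The momentum determines the relative position of the two zeros up to $o(1)$.
\item[Step 2.] The difference of the two waves is controlled by its size near the zeros.
\item[Step 3.] The normalized difference has a nonzero limit generated by symmetries, and the equality of the momenta forces this limit to vanish.
\end{itemize}

\subsection{The location of the zeros}
At level one there are two cores, of degrees $\pm1$. By Proposition \ref{facts}(b), \eqref{small} and the invertibility of $\nabla V_\pm(0)$, the wave $u$ has exactly two zeros $a_\pm$. We take them as the cores, so that $u(a_\pm+\cdot)\to e^{i\beta_\pm}V_\pm$.

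Let $\chi_0$ be a smooth radial cutoff, equal to $0$ on $B_1$ and to $1$ outside $B_2$. For fixed $\ell\ge L+1$ put $\zeta_\ell=\chi_0((\cdot-a_+)/\ell)\,\chi_0((\cdot-a_-)/\ell)$. For maps $U$ that do not vanish on $\ell\le|y|\le2\ell$, define
\[
I_\ell(U)=\frac12\int_{B_{2\ell}}y\,\curl\big(j_U+\chi_0(y/\ell)\,\eta_U\nabla\theta_U\big)\,dy .
\]
This functional is smooth on an open subset of $C^2(\overline B_{2\ell})$, and it is invariant under constant phase changes.

\begin{lemma}\label{mom}
We have
\begin{equation}\label{momf}
P\,\ee_1=\pi(a_+-a_-)+\sum_\pm I_\ell\big(u(a_\pm+\cdot)\big)-\frac12\int\zeta_\ell\,\eta\,v^\perp .
\end{equation}
Moreover, $I_\ell(V_\pm)=0$, and for $\xi\in\R^2$,
\begin{equation}\label{dI}
dI_\ell(V_\pm)[-\xi\cdot\nabla V_\pm]=\pm\pi\xi+O(|\xi|\ell^{-2}).
\end{equation}
\end{lemma}

\begin{proof}
The field $k=j+\zeta_\ell\eta\nabla\theta$ equals $\nabla\theta$ on $\Om_{2\ell}$. So $\curl k$ is supported in the two discs $\overline{B_{2\ell}(a_\pm)}$, where its integrals are $\pm2\pi$. Insert $2J=\curl k-\curl(\zeta_\ell\eta v)$ into \eqref{globP}. Since $\int x\curl G=\int G^\perp$ for fields $G=O(|x|^{-3})$, we obtain \eqref{momf}.

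The Jacobian of $V=V_\pm$ is radial, is $O(|y|^{-4})$, and has integral $\pm\pi$. The same computation therefore gives, for small $t$,
\[
I_\ell\big(V(\cdot-t\xi)\big)=\pm\pi t\xi+\frac12\int\chi_0\Big(\frac{y+t\xi}\ell\Big)\,\eta_V(\nabla\theta_V)^\perp\,dy .
\]
The field $\eta_V\nabla\theta_V$ is odd and is $O(|y|^{-3})$. Evaluating and differentiating at $t=0$ gives the remaining claims.
\end{proof}

Let $n\to\infty$ and then $\ell\to\infty$ in \eqref{momf}. By \eqref{tails}, $\pi(a_+-a_-)-P\ee_1\to0$, and the same holds for $\tilde u$. After translating $\tilde u$ we may thus assume
\begin{equation}\label{zeros}
\tilde a_-=a_-,\qquad\tilde a_+-a_+\to0 .
\end{equation}
From now on we use the points $a_\pm$ as cores for both waves, with the same $L$, $\zeta$ and $\zeta_\ell$. The estimates of Section \ref{secQ} and the identity \eqref{momf} hold for $\tilde u$ with this choice.

\subsection{Estimates for the difference}
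The map $\tilde u/u$ has degree zero around each core. Hence there is a smooth real function $\varphi$ on $\Om_L$ with $\tilde u/\tilde\rho=e^{i\varphi}u/\rho$. It is bounded, because both waves have limits at infinity. Put
\[
s=\tilde\rho-\rho,\qquad\gamma=\tilde c-c,\qquad A_\pm=B_{L+1}(a_\pm)\setminus B_L(a_\pm).
\]
Let $\alpha_\pm$ be the mean value of $\varphi$ on $A_\pm$, and define
\[
z_\pm=e^{-i\alpha_\pm}\tilde u-u,\qquad M=\sum_\pm\|z_\pm\|_{H^1(B_{L+1}(a_\pm))},\qquad X^2=\int_{\Om_L}\big(|\nabla\varphi|^2+|\nabla s|^2+s^2\big).
\]
We make no claim about $\alpha_+-\alpha_-$. By \eqref{zeros}, $z_\pm(a_\pm+\cdot)\to0$ in $C^k_{loc}$, and $\varphi-\alpha_\pm\to0$ uniformly on $A_\pm$. Hence $M\to0$ and
\begin{equation}\label{ann}
\|\varphi-\alpha_\pm\|_{H^1(A_\pm)}+\|s\|_{H^1(A_\pm)}\le CM .
\end{equation}

\begin{lemma}\label{diff}
We have $X\le CM$, $|\gamma|\le CcM$ and
\begin{equation}\label{difftail}
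\int_{\Om_\ell}|\tilde\eta\tilde v-\eta v|\le\omega(\ell)\,M .
\end{equation}
\end{lemma}

\begin{proof}
The momenta are equal, so \eqref{globP} gives $2\gamma P=\int(\tilde\eta^2-\eta^2)$. Since $\|\eta\|_2+\|\tilde\eta\|_2\le C$ and $cP\to2\pi$,
\begin{equation}\label{gam}
|\gamma|\le Cc\,(M+X).
\end{equation}
By \eqref{cons}, the field $\mathcal J=\tilde j-\frac{\tilde c}2\tilde\eta\ee_2-j+\frac c2\eta\ee_2$ is divergence free in the whole plane, and it is $O(|x|^{-2})$. On $\Om_L$,
\[
\mathcal J=\tilde\rho^2\nabla\varphi+(\rho+\tilde\rho)\,s\,\big(\nabla\theta+\tfrac c2\ee_2\big)-\tfrac\gamma2\tilde\eta\,\ee_2 .
\]
Let $\Phi=\varphi$ on $\Om_{L+1}$, $\Phi=\alpha_\pm+\zeta(\varphi-\alpha_\pm)$ on $A_\pm$, and $\Phi=\alpha_\pm$ on $B_L(a_\pm)$. This is a smooth bounded function, so $\int\mathcal J\cdot\nabla\Phi=0$. With \eqref{ann} we get
\begin{equation}\label{e1}
\int_{\Om_{L+1}}\tilde\rho^2|\nabla\varphi|^2\le C_*(\delta_0+c)X^2+C|\gamma|X+C(M+|\gamma|)M .
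\end{equation}
Here and below $C_*$ denotes an absolute constant. Subtracting the equations \eqref{amp} for the two waves gives, on $\Om_L$,
\begin{equation}\label{seq}
-\Delta s+Ws=-\tilde\rho\,(\nabla\theta+\nabla\tilde\theta+c\ee_2)\cdot\nabla\varphi-\gamma\tilde\rho\,\partial_2\tilde\theta,
\end{equation}
where $W=|\nabla\theta|^2+c\,\partial_2\theta+\rho^2+\rho\tilde\rho+\tilde\rho^2-1\ge1$. Testing with $\zeta s$ and using \eqref{tails}, we obtain
\begin{equation}\label{e2}
\int_{\Om_{L+1}}(|\nabla s|^2+s^2)\le C_*(\delta_0+c)X^2+C|\gamma|\big(\lc\big)^{1/2}X+CM^2 .
\end{equation}
Add \eqref{e1} and \eqref{e2}, and use \eqref{ann} and \eqref{gam}. As $\delta_0$ is small and $c^2\lc\to0$, this yields $X\le CM$. Then \eqref{gam} gives $|\gamma|\le CcM$.

On $\Om_{L+1}$ we have $\tilde\eta\tilde v-\eta v=\tilde\eta\nabla\varphi-(\rho+\tilde\rho)sv$. The first term contributes at most $\|\tilde\eta\|_{L^2(\Om_\ell)}X\le\omega(\ell)M$ to \eqref{difftail}. For the second, \eqref{kato} and \eqref{seq} give $|\zeta s|\le Y*f_1+Y*f_2$, where
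\[
f_1=C(|v|+|\tilde v|)|\nabla\varphi|+C\mathbf 1_{A_+\cup A_-}(|s|+|\nabla s|),\qquad f_2=C\big(c\,\zeta|\nabla\varphi|+|\gamma||\tilde v|\big).
\]
Since $\|v\|_6+\|\tilde v\|_6\le C$, H\"older's inequality gives $\|f_1\|_{3/2}\le CM$. Also $\|f_2\|_2\le Cc(\lc)^{1/2}M$. Therefore
\[
\int_{\Om_\ell}|s||v|\le CM\|v\|_{L^3(\Om_\ell)}+CM\,c\lc=\omega(\ell)M .\qedhere
\]
\end{proof}

\subsection{The proof of uniqueness}

\noindent{\bf Proof of Proposition \ref{uniq}:}
If $M=0$, then $X=0$. In that case $\varphi$ is constant on the connected set $\Om_L$, so $\alpha_+=\alpha_-$ and $\tilde u=e^{i\alpha_+}u$ everywhere. Suppose, for contradiction, that $M>0$ for all large $n$. For either sign put
\[
U=e^{-i\beta_\pm}u(a_\pm+\cdot),\qquad w_n=M^{-1}e^{-i\beta_\pm}z_\pm(a_\pm+\cdot),\qquad\tilde U=U+Mw_n .
\]
Both $U$ and $\tilde U$ converge to $V_\pm$ in $C^k_{loc}$, and
\[
\Delta w_n+ic\,\partial_2w_n+(1-|U|^2)w_n-\langle U+\tilde U,w_n\rangle\tilde U=-\frac\gamma M\,i\partial_2\tilde U .
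\]
On $\Om_L$ we have $|z_\pm|\le|s|+C|\varphi-\alpha_\pm|$. By Lemma \ref{diff} and Poincar\'e's inequality, $w_n$ is bounded in $L^2_{loc}(\R^2)$, and $\gamma/M\to0$. By elliptic regularity, a subsequence converges in $C^2_{loc}$ to a solution $w_\pm$ of \eqref{lin} with $V=V_\pm$. The definition of $M$ gives
\begin{equation}\label{norm}
\|w_+\|_{H^1(B_{L+1})}+\|w_-\|_{H^1(B_{L+1})}=1 .
\end{equation}

For $|y|>L$ write $w_\pm=V_\pm(s_\pm/\varrho+i\varphi_\pm)$ with $s_\pm,\varphi_\pm$ real. These functions are the local limits of $s/M$ and $(\varphi-\alpha_\pm)/M$, translated by $a_\pm$. Hence $s_\pm$ and $\nabla\varphi_\pm$ are square integrable on $\{|y|>L\}$, and $\varphi_\pm$ has mean zero on $B_{L+1}\setminus B_L$. By Lemma \ref{bdd} in Appendix \ref{appB}, $w_\pm$ is bounded. Proposition \ref{facts}(c) then gives
\[
w_\pm=-\xi_\pm\cdot\nabla V_\pm+it_\pm V_\pm,\qquad\xi_\pm\in\R^2,\quad t_\pm\in\R .
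\]
Both waves vanish at $a_-$, so $w_-(0)=0$. Hence $\xi_-=0$.

Now subtract the identities \eqref{momf} for $u$ and $\tilde u$. They have the same left-hand side and the same base points $a_\pm$. Divide by $M$ and let $n\to\infty$ with $\ell$ fixed. The phase invariance of $I_\ell$, together with \eqref{dI} and \eqref{difftail}, gives
\[
\pi|\xi_+|\le C|\xi_+|\ell^{-2}+\limsup_{n\to\infty}\omega(\ell).
\]
Letting $\ell\to\infty$, we find $\xi_+=0$. Then $\varphi_\pm\equiv t_\pm$, and the zero mean condition gives $t_\pm=0$. So $w_+=w_-=0$, which contradicts \eqref{norm}. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thmU}:}
Let $C_1$ be given by Theorem \ref{thmQ} for $K=6\pi$ and $\epsilon=1$, and put $C_0=C_1+1$. If either assertion failed, there would be waves $u_n$ with $c_n\to0$, satisfying the corresponding hypothesis, none of them equivalent to $Q_{c_n}$. The hypothesis excludes levels $m\ge3$, and Proposition \ref{not2} excludes $m=2$. So a subsequence has level one, and $cP\to2\pi$.

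By Proposition \ref{known} there is a wave $\tilde u$, of speed $\tilde c$, that minimizes the energy at momentum $P=P(u)$. Then $E(\tilde u)\le E(u)\le2\pi\lc+C$. By \eqref{globP}, $\tilde cP\le2E(\tilde u)$, so $\tilde c\le Cc\lc$. Hence $\tilde c\to0$ and $E(\tilde u)\le(2\pi+o(1))\log(1/\tilde c)$. Thus a subsequence of $\tilde u$ also has level one.

By Proposition \ref{uniq}, $u$ is equivalent to $\tilde u$ along a subsequence. Since $P\to\infty$, Proposition \ref{known} shows that $u$ is equivalent to some $Q_{c'}$. A wave determines its speed through \eqref{TW}, because $\partial_2u\not\equiv0$. So $c'=c$, a contradiction. \qed

\section{Orbital stability and optimality of the threshold}\label{secS}

\subsection{Uniqueness implies orbital stability}

\noindent{\bf Proof of Corollary \ref{corS}:}
(i) The preceding proof shows that, for small $c$, the wave $u$ is a minimizer with large momentum. By Proposition \ref{known}, the set of minimizers at that momentum is the orbit of $u$, and this set is stable. The waves of \cite{BS} satisfy the energy bound for small $c$, by \eqref{BSenergy}.

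(ii) Suppose that $E\le6\pi\log P-C_2$ with $P$ large. By \eqref{globP}, $c\le12\pi P^{-1}\log P$. So $c$ is small and $E\le7\pi\lc$. Theorem \ref{thmQ} gives $cP\le C$, with an absolute constant, and hence $E\le6\pi\lc+C-C_2$. For $C_2$ large enough, part (i) applies. \qed

\subsection{The six-vortex waves}
For every small $c$, Liu and Wei \cite{LW} construct a wave such that
\begin{equation}\label{LWform}
\Big\|u-\prod_{i=1}^3V_+(\cdot-a_i)\,V_-(\cdot-a_{i+3})\Big\|_\infty\to0\quad\text{as }c\to0,
\end{equation}
where the six points $a_i$ have mutual distances of order $1/c$. Such a wave is not equivalent to $Q_c$. The next proposition therefore shows that Theorem \ref{thmU} is optimal.

\begin{proposition}\label{sharp}
Waves satisfying \eqref{LWform} have $E=6\pi\lc+O(1)$ and $cP\to6\pi$.
\end{proposition}

\begin{proof}
Along any sequence $c\to0$, the conclusion of Lemma \ref{cores} holds for a subsequence, with these six cores. Parts (i) and (ii) of Lemma \ref{ext} use only that conclusion, so $\|\eta\|_2\le C+Cc\|v\|_2$. By \eqref{benergy}, $\|b\|_2^2\le C\lc$. By \eqref{F} and \eqref{hodge},
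\[
\|v\|_2\le\|b\|_2+\delta_0\|v\|_2+C+c\|\eta\|_2 .
\]
It follows that $\|v\|_2^2\le C\lc$ and $\|\eta\|_2\le C$. Thus \eqref{H} holds by \eqref{globP}, and Proposition \ref{quant} applies with $m=3$.
\end{proof}

\appendix

\section{The far field of two distant pairs}\label{appA}

The distance $\ell$ between the pairs has no upper bound in terms of $c$. For this reason the linear term of order $c^2$ in \eqref{F} must be kept in the principal part of the equation.

\begin{lemma}\label{far}
In Case 2 of the proof of Proposition \ref{not2}, for every compact $\mathcal K\subset\mathbb C\setminus\{0,p\}$,
\[
c\ell^2v(a+\ell\,\cdot)\to w\ \text{ in }L^2(\mathcal K)\qquad\text{and}\qquad c\ell\,\|\sigma\|_{H^1(a+\ell\mathcal K)}\to0,
\]
where $\bar w=-2i\big(z^{-2}+(z-p)^{-2}\big)$.
\end{lemma}

\begin{proof}
\emph{Step 1. A representation formula.} Put $R=1/c$, $\kappa=1-c^2/2$ and $A=\operatorname{diag}(1,\kappa)$. On $\Om_L$, equation \eqref{amp} reads
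\[
\eta=|\nabla\theta|^2+c\,\partial_2\theta-\Delta\log\rho-|\nabla\log\rho|^2 .
\]
Hence $\eta-cv_2=q-\dv g$ on $\R^2$, where
\[
g=\zeta\nabla\log\rho,\qquad q=(1-\zeta)\eta+\zeta|\nabla\theta|^2+\nabla\zeta\cdot\nabla\log\rho-\zeta|\nabla\log\rho|^2 .
\]
By \eqref{F}, $\dv(Av)=\dv G$, where
\[
G=\eta v-(1-\zeta)j+\tfrac c2(\eta-cv_2)\ee_2=G_1-\tfrac c2(\dv g)\ee_2,\qquad G_1=\eta v-(1-\zeta)j+\tfrac c2q\,\ee_2 .
\]
Proposition \ref{quant} gives $\|G_1\|_1\le C\log R$ and $\|g\|_2\le C$. As in \eqref{hodge},
\[
v=b_A+\mathcal R_AG,\qquad b_A=\frac{\sqrt\kappa\,x^\perp}{2\pi(\kappa x_1^2+x_2^2)}*\mu,\qquad\mathcal R_A=\nabla(\dv A\nabla)^{-1}\dv .
\]
Uniformly in $c$, the operator $\mathcal R_A$ is bounded on $L^2$, and away from the origin its kernel is $O(|x|^{-2})$ with gradient $O(|x|^{-3})$.

\emph{Step 2. A local estimate.} Let $t(x)$ be the distance from $x$ to the cores, and let $B_x=B_{t(x)/8}(x)$. For a disc $B$ write $\mathcal W(B)=\|v\|_{L^2(B)}+\|\sigma\|_{L^2(B)}$. Let $t=t(x)\ge R^{1/2}$. Take a cutoff $\chi$ equal to $1$ on $2B_x$ and supported in $3B_x$, with $|\nabla\chi|\le C/t$. By \eqref{small}, $|G|\le o(1)(|v|+|\sigma|)$ on $3B_x$, so
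\[
\|\mathcal R_A(\chi G)\|_2\le o(1)\,\mathcal W(3B_x).
\]
On $B_x$, the kernel bounds and one integration by parts in the term containing $\dv g$ give
\[
|\mathcal R_A((1-\chi)G)|\le Ct^{-2}\big(\|G_1\|_1+c\|g\|_2\big)\le Ct^{-2}\log R .
\]
Combining these bounds with \eqref{cacc}, we get, uniformly for $t(x)\ge R^{1/2}$,
\begin{equation}\label{local}
\|v-b_A\|_{L^2(B_x)}+\|\sigma\|_{H^1(B_x)}\le o(1)\,\mathcal W(3B_x)+\frac{C\log R}{t(x)} .
\end{equation}

\emph{Step 3. Absorption.} Each pair has degree zero and diameter $O(R)$. Therefore $|b_A|\le CR/t^2$ wherever $t\ge R^{1/2}/2$, and $t(x)\|b_A\|_{L^2(B_x)}\le CR$ for $t(x)\ge R^{1/2}$. Put
\[
\mathcal N=\sup\{t(x)\mathcal W(B_x)\mid t(x)\ge R^{1/2}\}.
\]
This number is finite for each $n$, by Proposition \ref{facts}(a). If $R^{1/2}/2\le t(y)\le R^{1/2}$, then \eqref{tails} gives $t(y)\mathcal W(B_y)\le C(R\log R)^{1/2}\le R$. The disc $3B_x$ is covered by a bounded number of discs $B_y$ with $y\in3B_x$, and for these $\frac58t(x)\le t(y)\le\frac{11}8t(x)$. Hence $t(x)\mathcal W(3B_x)\le C(\mathcal N+R)$. Now \eqref{local} gives $\mathcal N\le CR+o(1)\mathcal N$, so $\mathcal N\le CR$. Returning to \eqref{local}, we obtain
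\begin{equation}\label{farest}
\sup_{t(x)\ge R^{1/2}}t(x)\big(\|v-b_A\|_{L^2(B_x)}+\|\sigma\|_{H^1(B_x)}\big)=o(R).
\end{equation}

\emph{Step 4. The limit.} The part of $\mu$ that belongs to one pair has integral zero, is supported in a disc of radius $O(R)=o(\ell)$, and has first moment $4\pi R(\ee_1+o(1))$. Taylor's formula shows that, uniformly for $y\in\mathcal K$,
\[
\frac{\ell^2}R\,b_A(a+\ell y)\to-2\partial_1\Big(\frac{y^\perp}{|y|^2}+\frac{(y-p)^\perp}{|y-p|^2}\Big)=w(y).
\]
The set $a+\ell\mathcal K$ is covered by a bounded number of discs $B_x$ with $t(x)$ comparable to $\ell$. Thus \eqref{farest} gives both assertions.
\end{proof}

\section{A boundedness lemma for the linearized equation}\label{appB}

\begin{lemma}\label{bdd}
Let $w$ solve \eqref{lin} with $V=V_\pm$, and write $w=V(s/\varrho+i\varphi)$ for $|y|>L$, with $s$ and $\varphi$ real. If $s$ and $\nabla\varphi$ are square integrable on $\{|y|>L\}$, then $w$ is bounded.
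\end{lemma}

\begin{proof}
Let $B$ be a unit disc in $\{|y|>L\}$, and let $\varphi_B$ be the mean of $\varphi$ on $B$. The function $w-i\varphi_BV$ solves \eqref{lin}. By Poincar\'e's inequality, its norm in $L^2(B)$ is bounded independently of $B$. Interior estimates then show that $s$ and $\nabla\varphi$ are bounded on $\mathcal O=\{|y|>L+1\}$.

The scalar product of \eqref{lin} with $iV$ gives $\dv(\varrho^2\nabla\varphi+2\varrho s\nabla\theta_V)=0$. That is,
\[
\Delta\varphi=\dv H\quad\text{in }\mathcal O,\qquad H=(1-\varrho^2)\nabla\varphi-2\varrho s\nabla\theta_V .
\]
Since $|H|\le C(|\nabla\varphi|+|s|)/|y|$, we have $H\in L^{3/2}\cap L^\infty(\mathcal O)$. Extend $H$ by zero, and put
\[
\varphi_1(y)=\frac1{2\pi}\int\frac{y-y'}{|y-y'|^2}\cdot H(y')\,dy' .
\]
The kernel lies in $L^1+L^3$, so $\varphi_1$ is bounded. Also $\nabla\varphi_1=\mathcal RH\in L^2$. The difference $\varphi-\varphi_1$ is harmonic in $\mathcal O$ and has square integrable gradient, so it is bounded near infinity. Hence $\varphi$ is bounded near infinity, and $w$ is bounded.
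\end{proof}

\end{document}
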